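\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[bottom=3cm, top=3cm, left=2cm, right=2cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{lmodern}
\usepackage{framed}
\usepackage{changepage}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Sh}{\mathsf{S}}
\newcommand{\Ch}{\mathsf{C}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\pv}{p.v.}

\title{\textbf{Asymptotic stability of small solitary waves for the 1D Hartree equation with an arbitrary short-range interaction}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{adjustwidth}{80pt}{80pt}
{\small \textsc{Abstract.} We study the equation $i\,\partial_t\psi+\partial_x^2\psi+(K*|\psi|^2)\psi=0$ on the line, where $K$ is an even, exponentially decaying signed measure with positive integral. We prove that its small solitary waves are asymptotically stable in the energy space whenever $K$ is not a multiple of the Dirac mass. In that remaining case, which is the integrable cubic equation, the property is known to fail. No symmetry of the perturbation, spectral condition or Fermi golden rule is assumed. The first non-zero moment of $K$ of positive order decides whether there is an internal mode, and when there is one we show that the Fermi golden rule always holds.}
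\end{adjustwidth}

\section{Introduction}
This paper concerns the Hartree equation
\begin{equation}\label{NLS}
i\,\partial_t\psi+\partial_x^2\psi+(K*|\psi|^2)\psi=0,\qquad (t,x)\in\R\times\R .
\end{equation}
It is the mean-field equation of bosons with pair potential $-K$ (see \cite{FL}), and it describes light beams in media with a non-local response (see \cite{KB}). Our only hypothesis on the kernel is
\[ (H)\ :\quad K\text{ is an even real Borel measure},\quad K(\R)=1,\quad \int_\R e^{a_0|x|}\dd|K|(x)<\infty\ \text{ for some }a_0>0 . \]
Any kernel with positive integral can be normalized in this way. The choice $K=\delta_0$ gives the cubic Schrödinger equation.

The non-linearity is a smooth map on $H^1(\R)$, and the quantities
\[ \int_\R|\psi|^2,\qquad \im\int_\R\overline\psi\,\partial_x\psi,\qquad \int_\R\Big(\frac12|\partial_x\psi|^2-\frac14(K*|\psi|^2)|\psi|^2\Big) \]
are conserved. By the Gagliardo--Nirenberg inequality, \eqref{NLS} therefore defines a global continuous flow on $H^1(\R)$, which preserves the Schwartz class (see \cite{Ca}). The flow commutes with translations, phase rotations and Galilean boosts.

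The function $e^{i\omega t}\phi_\omega(x)$, with $\phi_\omega$ real, solves \eqref{NLS} when
\begin{equation}\label{eqphi}
\phi_\omega''=\omega\phi_\omega-(K*\phi_\omega^2)\phi_\omega .
\end{equation}
The following facts are standard, and a short proof is included in section 2.

\begin{leftbar}
\textbf{Proposition 1.} Assume $(H)$. For $\omega>0$ small, \eqref{eqphi} has an even solution $\phi_\omega$, depending smoothly on $\omega$, such that $\omega^{-1/2}\phi_\omega(\cdot/\sqrt\omega)\to\sqrt2\sech$ in $H^2(\R)$ as $\omega\to0$. For $\omega_0$ small there is $C>0$ such that, if $\delta=\|\psi(0)-\phi_{\omega_0}\|_{H^1}$ is small enough, then
\[ \sup_{t\in\R}\ \inf_{(\gamma,y)\in\R^2}\|\psi(t,\cdot+y)-e^{i\gamma}\phi_{\omega_0}\|_{H^1}\leqslant C\delta . \]
\end{leftbar}

We ask whether such a solution converges to a solitary wave. For Hartree equations this question was raised by Fröhlich and Lenzmann \cite[section 4.4]{FL}. We know of no answer for \eqref{NLS} with a non-local kernel.

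Much more is known for local non-linearities. For the cubic equation the answer in $H^1(\R)$ is negative, because there are time-periodic two-solitons arbitrarily close to the soliton (see \cite{ZS} and the discussion in \cite{Ma0}); it is positive in weighted spaces (see \cite{Li} and its references). Martel \cite{Ma1,Ma0} proved asymptotic stability in $H^1(\R)$ for the cubic-quintic equations, and conjectured it for generic small local perturbations of the cubic equation. Rialland \cite{Ri1,Ri2} treated the non-linearities $|\psi|^2\psi+g(|\psi|^2)\psi$ under a sign condition on $g$. In the presence of an internal mode, \cite{Ma0} and \cite{Ri2} deal with even solutions, and \cite{Ri2} assumes a Fermi golden rule. For $g(s)=s^\sigma$ that rule is proved there for $\sigma$ near $1$ and checked numerically in general. Cuccagna and Maeda \cite{Cu} treated pure powers close to $3$. For results in weighted spaces under spectral hypotheses, see \cite{Co}.

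These works suggest that integrability is the only obstruction to the asymptotic stability of small solitary waves. We prove that this is exactly the case among short-range two-body interactions.

The linearization of \eqref{NLS} around $\phi_\omega$ involves the operators
\[ \mathcal L_-=-\partial_x^2+\omega-K*\phi_\omega^2,\qquad \mathcal L_+f=\mathcal L_-f-2\phi_\omega\,K*(\phi_\omega f), \]
and the spectral problem
\begin{equation}\label{sysL}
\mathcal L_+\mathcal V_1=\lambda\mathcal V_2,\qquad \mathcal L_-\mathcal V_2=\lambda\mathcal V_1 .
\end{equation}
We call a solution \textit{admissible} if its derivative belongs to $L^2$. This class contains the eigenfunctions, embedded or not, and the resonances at the threshold $\lambda=\omega$. An \textit{internal mode} is an eigenfunction with $0<\lambda<\omega$.

If $K\neq\delta_0$, its Fourier transform is analytic and not constant. Hence there is a least integer $n\geqslant1$ such that
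\[ c_K:=\frac{(-1)^n}{(2n)!}\int_\R x^{2n}\dd K(x)\neq0 . \]

\begin{leftbar}
\textbf{Theorem 1.} Assume $(H)$ and $K\neq\delta_0$, and let $\omega>0$ be small enough.
\begin{itemize}
\item If $c_K<0$, then \eqref{sysL} has no non-zero admissible solution with $\lambda>0$.
\item If $c_K>0$, then it has exactly one, up to a constant factor. This solution is an even internal mode with $\lambda=\omega(1-\kappa^2)$. As $\omega\to0$, the number $\kappa$ and the Fermi golden rule constant $\Gamma$ defined in \eqref{Gamma} satisfy
\[ \kappa\sim\tfrac14I_n\,c_K\,\omega^n,\qquad \Gamma\sim\Gamma_n\,c_K\,\omega^n, \]
where the explicit numbers $I_n>0$ and $\Gamma_n<0$ depend only on $n$.
\end{itemize}
\end{leftbar}

\textit{Remark 1.} Every non-negative kernel other than $\delta_0$, such as a Gaussian or $\frac12e^{-|x|}$, falls in the first case. The kernel $2\delta_0-\frac12e^{-|x|}$, a contact attraction competing with a non-local repulsion, falls in the second. Every value of $n$ occurs with both signs. One has $I_1=8/3$ and $\Gamma_1=-8\pi/\cosh(\pi/2)$.

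An internal mode oscillates without damping under the linearized flow. The condition $\Gamma\neq0$ says that its second harmonic radiates, which is the damping mechanism identified in \cite{Si,BP,SW}. Our main result is the following.

\begin{leftbar}
\textbf{Theorem 2.} Assume $(H)$ and $K\neq\delta_0$, and let $\omega_0>0$ be small enough. There exist $\delta_*,C>0$ with the following property. Let $\psi$ be a solution of \eqref{NLS} with $\delta=\|\psi(0)-\phi_{\omega_0}\|_{H^1}\leqslant\delta_*$. Then there are $\omega_+,\beta_+\in\R$ with $|\omega_+-\omega_0|+|\beta_+|\leqslant C\delta$, and $C^1$ functions $\gamma,y:[0,+\infty)\to\R$ with $\dot\gamma\to\omega_++\beta_+^2$ and $\dot y\to2\beta_+$, such that for every bounded interval $I$,
\[ \lim_{t\to+\infty}\big\|e^{-i\gamma(t)}\psi(t,\cdot+y(t))-e^{i\beta_+x}\phi_{\omega_+}\big\|_{L^\infty(I)}=0 . \]
\end{leftbar}

\textit{Remark 2.} The conclusion is false for $K=\delta_0$, as recalled above. Thus Theorem 2 characterizes the cubic equation among all the equations \eqref{NLS} satisfying $(H)$.

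\textit{Remark 3.} As in \cite{Ma0,Ri2}, the result is restricted to small frequencies and the convergence is local in space. We prove nothing about large solitary waves or about kernels with algebraic tails.

Three steps of the proof follow known patterns. The virial estimate at large scale comes from Kowalczyk, Martel and Muñoz \cite{Ko1} and from \cite{Ma1}. The functional that controls the internal mode comes from \cite{Ko2,Ma0}. The use of the mass to obtain the convergence of the frequency comes from \cite{Cu}. Two steps need other arguments.

First, \cite{Ma1,Ma0,Ri1,Ri2} rest on a Darboux factorization of $\mathcal L_+\mathcal L_-$, which is not available when $\mathcal L_+$ is non-local. Cuccagna and Maeda observed that a local estimate for the linearized flow can take its place, and they obtain one from Kato smoothing (see \cite{Cu,CDM}). We show that much less is needed. The list of admissible solutions implies a sufficient estimate by compactness at each time frequency (Lemma 8), with no resolvent or dispersive bound. Deducing an estimate from a linear rigidity statement is in the spirit of \cite{MM}.

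Second, the perturbation of the cubic equation may appear at any order $n$, so infinitely many Fermi golden rule constants must be shown to be non-zero. We write $\Gamma$ as the value of a functional which is stationary at a complex two-soliton of the cubic equation. Its first variation then requires no correction to the eigenfunctions, and reduces to one explicit integral. Melnikov integrals play a similar role in Denzler's study of the sine-Gordon breather \cite{De}.

The paper is organized as follows. Section 2 contains the spectral analysis. The solution is decomposed in section 3, and the virial estimate is proved in section 4. In section 5 we establish the Fermi golden rule, which completes the proof of Theorem 1. It is used in section 6 to control the internal mode. Section 7 contains the local estimate, and Theorem 2 is proved in section 8.

From now on $(H)$ holds and $K\neq\delta_0$. We write $\langle u,v\rangle=\re\int_\R u\overline v$, $\|\cdot\|$ for the $L^2$ norm, and $\|f\|_b=\|e^{b|x|}f\|$ for the norm of $L^2_b$. The space $H^k_b$ consists of the functions whose derivatives of order at most $k$ belong to $L^2_b$. For pairs we set $f\cdot g=f_1g_1+f_2g_2$, $\check f=(f_2,f_1)$ and $\sigma f=(f_1,-f_2)$. We abbreviate
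\[ s=\sech x,\qquad T=\tanh x,\qquad \Sh(k)=\sinh\frac{\pi k}2,\qquad \Ch(k)=\cosh\frac{\pi k}2 . \]
With $\hat f(k)=\int e^{-ikx}f$, we have
\begin{equation}\label{FT}
\hat s=\frac\pi\Ch,\qquad \hat T=-i\pi\pv\frac1\Sh,\qquad \widehat{s^2}=\frac{\pi k}\Sh,\qquad \widehat{sT}=-ik\hat s,\qquad \widehat{s^3}=\frac{1+k^2}2\,\hat s .
\end{equation}
In sections 2 and 5, except in the proof of Proposition 1, constants do not depend on $\omega_0$. Elsewhere $\omega_0$ is fixed and constants may depend on it, but they depend on the parameters $A$ and $\theta$ only when a subscript says so, and never on $\delta$ or on time.

\section{The linearized problem}

\subsection{Properties of the solitary waves}
Let $h=\sqrt{\omega_0}$ and $\psi(t,x)=h\,u(h^2t,hx)$. Then
\begin{equation}\label{NLSh}
i\,\partial_tu+\partial_x^2u+N(u)=0,\qquad N(u)=(K_h*|u|^2)u,\qquad K_h*f=\int_\R f(\cdot-hr)\dd K(r).
\end{equation}
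From now on $\omega$ denotes the rescaled frequency, which is close to $1$. Set
\[ \varepsilon=c_Kh^{2n},\qquad W=(-\partial_x^2)^n . \]
For $h$ small, $\int e^{4|r|}\dd|K_h|(r)\leqslant C$. By Taylor's formula, for $|b|\leqslant1$,
\begin{equation}\label{Kh}
\|K_h*f\|_b\leqslant C\|f\|_b,\qquad \|K_h*f-f\|_b\leqslant Ch\|f'\|_b,\qquad \|K_h*f-f-\varepsilon Wf\|_b\leqslant Ch|\varepsilon|\,\|f^{(2n+1)}\|_b .
\end{equation}
A superscript $0$ refers to the cubic case $h=0$, $\omega=1$. Thus $Q^0=\sqrt2\,s$ and $L_+^0=-\partial_x^2+1-6s^2$.

\begin{leftbar}
\textbf{Lemma 1.} For $(h,\omega)$ close to $(0,1)$, the equation $-q''+\omega q-N(q)=0$ has a unique even real solution $Q_\omega$ in a fixed neighborhood of $Q^0$ in $H^2$. The map $\omega\mapsto Q_\omega$ is smooth with values in each $H^k_{1/2}$. Set $Q=Q_1$ and $\Lambda=\partial_\omega Q_\omega|_{\omega=1}$. As $h\to0$, we have $\Lambda\to\frac12(xQ^0)'$ in $H^2_{1/2}$, and
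\begin{equation}\label{Qexp}
\|Q-Q^0\|_{H^2_{1/2}}\leqslant C|\varepsilon|,\qquad \big\|L_+^0(Q-Q^0)-\varepsilon Q^0\,W(2s^2)\big\|\leqslant Ch|\varepsilon| .
\end{equation}
\end{leftbar}

\textit{Proof.} Consider $\Phi_h(\omega,q)=-q''+\omega q-N(q)$ as a map from $\R\times H^2_{1/2}$ to $L^2_{1/2}$, restricted to even real functions. It is a polynomial, and by \eqref{Kh} its coefficients differ from those of $\Phi_0$ by $O(h)$. The operator $\partial_q\Phi_0(1,Q^0)=L_+^0$ is a compact perturbation of an isomorphism. It is injective on even functions, hence invertible. The implicit function theorem applies, both in these spaces and without weights. Since $\Phi_h(1,Q^0)=-\varepsilon Q^0W(2s^2)+O(h\varepsilon)$, we get \eqref{Qexp}. Higher derivatives are estimated from the equation. \hfill\qedsymbol

We define $\phi_{h^2}(x)=hQ(hx)$. By uniqueness, $\phi_{h^2\omega}(x)=hQ_\omega(hx)$. Note that $\langle Q,\Lambda\rangle>0$ for $h$ small.

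Let $\mathcal L_\omega=-\partial_x^2+\omega-N'(Q_\omega)$ and $\mathcal L=\mathcal L_1$. These operators are $\R$-linear and symmetric for $\langle\cdot,\cdot\rangle$, and
\begin{equation}\label{ker}
\mathcal L(iQ)=\mathcal LQ'=0,\qquad \mathcal L\Lambda=-Q,\qquad \mathcal L(ixQ)=-2iQ' .
\end{equation}
There is $c>0$ such that, for $h$ small,
\begin{equation}\label{coer}
\langle w,Q\rangle=\langle w,xQ\rangle=\langle w,i\Lambda\rangle=\langle w,iQ'\rangle=0\quad\Longrightarrow\quad\langle\mathcal Lw,w\rangle\geqslant c\|w\|_{H^1}^2 .
\end{equation}
For $h=0$ this is Weinstein's theorem \cite{We}. It persists because the quadratic form and the four linear forms converge in norm on $H^1$ as $h\to0$.

\textit{Proof of Proposition 1.} Only the stability remains. Let $\delta=\|u(0)-Q\|_{H^1}$. While $u$ stays near the orbit of $Q$, the implicit function theorem gives $u(t,\cdot+y)=e^{i(\gamma+\beta x)}(Q_\omega+w)$, where $w$ satisfies the conditions in \eqref{coer}. Set $p=|\omega-1|+|\beta|$. Conservation of mass and momentum gives $p\leqslant C(\delta+\|w\|_{H^1}^2)$. The functional $\mathcal S$, equal to the energy plus half the mass, is conserved and critical at $Q$. Therefore
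\[ O(\delta^2)=\mathcal S(u)-\mathcal S(Q)=\tfrac12\langle\mathcal Lw,w\rangle+O\big(p^2+p\|w\|_{H^1}+\|w\|_{H^1}^3\big). \]
By \eqref{coer} and a continuity argument, $p+\|w\|_{H^1}\leqslant C\delta$ for all times. \hfill\qedsymbol

\subsection{The admissible solutions}
For pairs $f=(f_1,f_2)$ we define
\[ L_\omega=-\partial_x^2+\omega-V_\omega,\qquad V_\omega f=(K_h*Q_\omega^2)f+K_h*\big(Q_\omega(f_1+f_2)\big)\,(Q_\omega,Q_\omega), \]
and we write $L=L_1$, $V=V_1$. Then $L(w,\overline w)=(\mathcal Lw,\overline{\mathcal Lw})$, and $L$ is symmetric for $\int f\cdot g$. With $\mathcal V_1=f_1+f_2$ and $\mathcal V_2=f_1-f_2$, the rescaled form of \eqref{sysL} is
\begin{equation}\label{spec}
Lf=\lambda\sigma f .
\end{equation}
The map $f\mapsto\check f$ changes $\lambda$ into $-\lambda$. By \eqref{Kh} and \eqref{Qexp},
\begin{equation}\label{Vest}
\|Vf\|_{1/8}\leqslant C\|f\|_{-1/8},\qquad \|(V-V^0)f\|_{1/8}\leqslant Ch\|f\|_{H^1_{-1/8}},\qquad \|(V-V^0)f\|_{1/8}\leqslant C|\varepsilon|\,\|f\|_{H^{2n+1}_{-1/8}} .
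\end{equation}

In the cubic case the solutions are explicit (Kaup \cite{Ka}). For $k\in\C$, the pair
\[ e_k=\big((T-ik)^2,\,-s^2\big)e^{ikx} \]
satisfies $L^0e_k=(1+k^2)\sigma e_k$. Let $\lambda>0$, $k^2=\lambda-1$ and $\ell=\sqrt{1+\lambda}$. A basis of solutions is $e_k$, $e_{-k}$, $\check e_{i\ell}$, $\check e_{-i\ell}$, with $e_{-k}$ replaced by $\partial_ke_k|_{k=0}$ when $\lambda=1$. The last two grow like $e^{\ell|x|}$, at opposite ends of the line. If $\lambda<1$, the first two grow like $e^{|k||x|}$ at opposite ends. If $\lambda>1$, their non-trivial combinations oscillate without decay. Finally $\partial_ke_k|_{k=0}$ grows linearly. Hence:
\begin{equation}\label{cubic}
\text{for $h=0$ and $\lambda>0$, the only admissible solutions are the multiples of $e_0$, with $\lambda=1$.}
\end{equation}
We set
\[ \xi^0=\sqrt2\,e_0=\sqrt2\,(T^2,-s^2),\qquad g^0=\sqrt2\,\re e_1=\sqrt2\,(2T\sin x-s^2\cos x,\,-s^2\cos x). \]

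\begin{leftbar}
\textbf{Lemma 2.} Let $(\lambda_0,f^0)$ be $(1,\xi^0)$ or $(2,g^0)$. For $(h,\omega,\lambda)$ close to $(0,1,\lambda_0)$, with $\lambda\in\C$, the even solutions of $L_\omega f=\lambda\sigma f$ in $H^2_{-1/8}$ form a line. It has a generator $f_{\omega,\lambda}$ which is smooth in $(\omega,\lambda)$, holomorphic in $\lambda$, real for real $\lambda$, and converges uniformly to its value at $h=0$ as $h\to0$. Moreover
\[ \|f_{1,\lambda}-f^0\|_{H^2_{-1/8}}\leqslant C\big(|\varepsilon|+|\lambda-\lambda_0|\big). \]
\end{leftbar}

\textit{Proof.} All operators act from $H^2_{-1/8}$ to $L^2_{-1/8}$, on even functions. The operator $-\partial_x^2+1+\lambda_0$ is invertible. The operator $-\partial_x^2+1-\lambda_0$ has a one-dimensional kernel, and it is onto by variation of constants from $x=0$. Since $V^0$ is compact, $L^0-\lambda_0\sigma$ is Fredholm of index $1$. Its kernel is spanned by $f^0$, by the above list. It is therefore invertible on a closed complement $Y$ of $f^0$, which we choose stable under conjugation. By \eqref{Vest}, the same holds for $L_\omega-\lambda\sigma$, with a uniformly bounded inverse. Take
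\[ f_{\omega,\lambda}=f^0-\big((L_\omega-\lambda\sigma)|_Y\big)^{-1}(L_\omega-\lambda\sigma)f^0 . \]
The estimate follows from the last bound in \eqref{Vest}. \hfill\qedsymbol

The next quantity decides on which side the resonance $\xi^0$ moves. For such edge bifurcations in the local case, see \cite{Pe,CG}.

\begin{leftbar}
\textbf{Lemma 3.} We have $\int_\R\xi^0\cdot(V-V^0)\xi^0=\varepsilon I_n+O(h\varepsilon)$, where
\[ I_n=\frac{16\,(2n+3)!}{\pi^{2n+4}}\bigg((4n+8)\sum_{j\geqslant1,\ j\text{ odd}}j^{-2n-4}-\pi^2\sum_{j\geqslant1}j^{-2n-2}\bigg)>0 . \]
\end{leftbar}

\textit{Proof.} We have $|\xi^0|^2=2-4s^2+4s^4$ and $Q^0(\xi^0_1+\xi^0_2)=2s''$. By \eqref{Kh} and \eqref{Qexp}, the integral equals
\[ \varepsilon\int_\R\Big(|\xi^0|^2\,W(2s^2)+4s''\,Ws''\Big)+8\int_\R Q^0(1-3s^2+3s^4)(Q-Q^0)+O(h\varepsilon). \]
From $L^0_+s=-4s^3$, $L_+^0s^3=-8s^3+6s^5$ and $L_+^0(s+xs')=-2s$ we get
\[ 4Q^0(1-3s^2+3s^4)=L_+^0Z,\qquad Z=\sqrt2\,(-3s-2xs'+2s^3). \]
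By \eqref{Qexp}, the second term above is $2\varepsilon\int ZQ^0\,W(2s^2)+O(h\varepsilon)$. The expansion therefore holds with
\[ I_n=\int_\R\Big(\big(2-8s^2-2(s^2)''-4x(s^2)'\big)W(2s^2)+4s''\,Ws''\Big). \]
The constant $2$ does not contribute, as $n\geqslant1$. Parseval's formula, \eqref{FT} and one integration by parts give
\[ I_n=2\pi\int_\R\Big(k^{2n+4}\big(\Sh^{-2}+\Ch^{-2}\big)-(2n+3)k^{2n+2}\,\Sh^{-2}\Big)\dd k . \]
For $k>0$ we have $\Sh^{-2}=4\sum_{j\geqslant1}je^{-j\pi k}$ and $\Sh^{-2}+\Ch^{-2}=8\sum_{j\text{ odd}}je^{-j\pi k}$, and the formula follows. It is positive because $4n+8\geqslant12>\pi^6/90$. \hfill\qedsymbol

Let $\mathcal D_0$ be the span of $(Q,-Q)$, $(\Lambda,\Lambda)$, $(Q',Q')$ and $(xQ,-xQ)$. By \eqref{ker}, $\sigma L$ is nilpotent on $\mathcal D_0$. We shall use the following remark several times. Let $f$ be a solution of \eqref{spec} with $f$ and $f'$ bounded. Let $\mathcal D'$ be a finite-dimensional space of Schwartz pairs on which $\sigma L-\lambda$ acts bijectively. Since $\int f\cdot(L-\lambda\sigma)\Phi=0$, we have
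\begin{equation}\label{orth}
\int_\R f\cdot\sigma\Phi=0\qquad\text{for all }\Phi\in\mathcal D' .
\end{equation}

\begin{leftbar}
\textbf{Proposition 2.} Let $h>0$ be small enough and $\lambda\in\R$.
\begin{itemize}
\item For $\lambda=0$, the admissible solutions of \eqref{spec} are spanned by $(Q,-Q)$ and $(Q',Q')$.
\item If $\varepsilon<0$, there is no non-zero admissible solution with $\lambda\neq0$.
\item If $\varepsilon>0$, the admissible solutions with $\lambda\neq0$ are the multiples of a real even pair $\xi$, with $\lambda=\lambda_1:=1-\kappa^2$, and of $\check\xi$, with $\lambda=-\lambda_1$. We have
\[ \kappa\sim\tfrac14I_n\varepsilon,\qquad \|\xi-\xi^0\|_{H^2_{-1/8}}\leqslant C\varepsilon,\qquad \int_\R\xi\cdot\sigma\xi>0 . \]
For $\omega$ close to $1$, this solution extends to a family of real even solutions of $L_\omega\xi_\omega=\lambda_\omega\sigma\xi_\omega$, smooth in $\omega$ with values in each $H^k_{4\kappa/5}$.
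\end{itemize}
\end{leftbar}

\textit{Proof.} We may restrict ourselves to real solutions of a given parity.

\textit{(A scalar estimate.)} Suppose that $-q''-\Omega q=G\in L^2_{1/8}$, with $\Omega\in\R$ and $q'\in L^2$. If $\Omega<0$, then $q=(-\partial_x^2-\Omega)^{-1}G$. If $\Omega\geqslant0$, variation of constants from $\pm\infty$ shows that on each half-line $q$ is an exponentially decaying function plus a free solution. The free solution has its derivative in $L^2$, so it is zero if $\Omega>0$ and constant if $\Omega=0$. In all cases $q'$ decays exponentially, and so does $q$ when $\Omega\neq0$. Multiply the equation by $q$ if $\Omega\leqslant0$, and by $2xq'+q$ if $\Omega>0$. This gives $\|q'\|^2\leqslant\int Gq$ and $2\|q'\|^2=\int G(2xq'+q)$ respectively. Applying this to both components of an admissible solution of \eqref{spec} and using \eqref{Vest}, we get
\begin{equation}\label{apriori}
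\|f'\|\leqslant C\|f\|_{-1/8},\qquad\text{uniformly in $h$ and $\lambda$.}
\end{equation}

\textit{(Small values of $\lambda$.)} Let $f$ be admissible with $|\lambda|<1$, so that $f\in H^2$. Set $w=(f_1+f_2)+i(f_1-f_2)$. Then
\[ \langle\mathcal Lw,w\rangle=2\lambda\int_\R f\cdot\sigma f\leqslant|\lambda|\,\|w\|^2 . \]
If $\lambda\neq0$ and $f\neq0$, then \eqref{orth} with $\mathcal D'=\mathcal D_0$ gives the conditions in \eqref{coer}. Hence $|\lambda|\geqslant c$ and $\lambda\int f\cdot\sigma f>0$. If $\lambda=0$, then $\langle w,Q\rangle=\langle w,iQ'\rangle=0$ by \eqref{ker}. We subtract multiples of $Q'$ and $iQ$ to obtain the two other conditions, and \eqref{coer} shows that the remainder is zero.

\textit{(Reduction to the threshold.)} Fix $r>0$. We claim that for $h$ small, every non-zero admissible solution with $\lambda>0$ is even and has $|\lambda-1|<r^2$. Otherwise there are $h_j\to0$ and solutions $f^{(j)}$, with eigenvalues $\lambda^{(j)}\geqslant\min(c,1)$ and $\|f^{(j)}\|_{-1/8}=1$, which are all odd or all satisfy $|\lambda^{(j)}-1|\geqslant r^2$. By \eqref{apriori} they are equicontinuous and bounded by $C(1+|x|)^{1/2}$. A subsequence therefore converges in $L^2_{-1/8}$ to some $f\neq0$ with $f'\in L^2$. By \eqref{Vest}, $\lambda^{(j)}\sigma f^{(j)}\to L^0f$ as distributions. So $\lambda^{(j)}$ converges, and $f$ contradicts \eqref{cubic}.

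\textit{(Analysis at the threshold.)} For small $\kappa\in\C$, let $f=f_{1,1-\kappa^2}$ be given by Lemma 2, and set
\[ D_h(\kappa)=\kappa f_1(0)-\int_0^{+\infty}e^{-\kappa x}(Vf)_1\dd x=\lim_{x\to+\infty}e^{-\kappa x}(f_1'+\kappa f_1)(x). \]
The two expressions agree because $-f_1''+\kappa^2f_1=(Vf)_1$ and $f_1'(0)=0$. Real values of $\lambda$ correspond to $\kappa\geqslant0$ or $\kappa\in i\R$. For such $\kappa$, if $f$ is admissible then $D_h(\kappa)=0$, by the first step. Conversely, if $\kappa>0$, then
\[ f_1=(-\partial_x^2+\kappa^2)^{-1}(Vf)_1+\kappa^{-1}D_h(\kappa)\cosh\kappa x,\qquad f_2=(-\partial_x^2+2-\kappa^2)^{-1}(Vf)_2, \]
so $D_h(\kappa)=0$ implies $f\in H^2$.

The function $D_h$ is holomorphic, real on the real axis, and converges uniformly to $D_0$ near $0$. We have $D_0(0)=0$. Since $f$ depends only on $\kappa^2$,
\[ D_0'(0)=\xi_1^0(0)-\int_0^{+\infty}x\,(\xi_1^0)''\dd x=\xi^0_1(+\infty)=\sqrt2 . \]
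By Rouché's theorem, for a small fixed $r$ and all small $h$, the function $D_h$ has exactly one zero $\kappa$ in the disc of radius $r$. This zero is simple and real, and $\kappa=-D_h(0)(1+o(1))/\sqrt2$.

To find $D_h(0)$, apply Green's formula to $f_{1,1}$ and $\xi^0$. The derivative of the first component of $f_{1,1}$ tends to $\pm D_h(0)$ at $\pm\infty$. Hence, by Lemmas 2 and 3 and \eqref{Vest},
\[ -2\sqrt2\,D_h(0)=\int_\R f_{1,1}\cdot(V-V^0)\xi^0=\varepsilon I_n+O(h\varepsilon). \]
Thus $\kappa\sim\frac14I_n\varepsilon$. If $\varepsilon<0$, this zero is negative and there is no admissible solution. If $\varepsilon>0$, there is exactly one, namely $\xi=f_{1,1-\kappa^2}$.

Finally, the same construction with $f_{\omega,\omega-\kappa^2}$ gives a function $D_h$ which is smooth in $\omega$. Its simple zero is smooth in $\omega$ and defines $(\lambda_\omega,\xi_\omega)$. The formula $\xi_\omega=(-\partial_x^2+\omega-\lambda_\omega\sigma)^{-1}V_\omega\xi_\omega$ gives the smoothness in $H^k_{4\kappa/5}$. \hfill\qedsymbol

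Let $\mathcal D=\mathcal D_0$ if $\varepsilon<0$, and $\mathcal D=\mathcal D_0\oplus\C\xi\oplus\C\check\xi$ if $\varepsilon>0$. The bilinear form $\int f\cdot\sigma g$ is non-degenerate on $\mathcal D$. Indeed, the summands are mutually orthogonal by \eqref{orth}, we have $\int\xi\cdot\sigma\xi\neq0$, and the only non-zero pairings between the generators of $\mathcal D_0$ are $2\langle Q,\Lambda\rangle$ and $2\langle xQ,Q'\rangle=-\|Q\|^2$.

\section{Decomposition of the solution}
Fix $h$ small. Let $\alpha=\kappa/5$ if $\varepsilon>0$ and $\alpha=1/10$ otherwise. Then $Q_\omega$, $\xi_\omega$ and their derivatives in $x$ and $\omega$ are $O(e^{-4\alpha|x|})$. We write the proof for $\varepsilon>0$. If $\varepsilon<0$, one sets $z=0$ and omits $\Psi_5$, $\Psi_6$ and sections 5 and 6.

For $z\in\C$ and a real pair $f$, set $[z,f]=zf_1+\overline zf_2$. Then
\begin{equation}\label{bracket}
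L_\omega f=\lambda\sigma f\quad\Longrightarrow\quad\mathcal L_\omega[z,f]=i\,[-i\lambda z,f].
\end{equation}
We use the even profile $P=Q_\omega+[z,\xi_\omega]$ and the functions
\[ (\Psi_1,\dots,\Psi_6)=\big(iP,\ \partial_\omega P,\ -P',\ ixP,\ [1,\xi_\omega],\ [i,\xi_\omega]\big). \]
Let $\Psi_j^*$ be their values at $(\omega,z)=(1,0)$. The pairs $(\overline{\Psi_j^*},\Psi_j^*)$ form a basis of $\mathcal D$. Consequently the linear map $\Pi$ with components
\[ \Pi_jf=\int_\R\big(f_1\overline{\Psi_j^*}-f_2\Psi_j^*\big) \]
is injective on $\mathcal D$. Since $\Pi_j(w,\overline w)=-2i\langle iw,\Psi_j^*\rangle$, the matrix $(\langle i\Psi_j^*,\Psi_k^*\rangle)$ is invertible.

\begin{leftbar}
\textbf{Lemma 4.} Let $u$ solve \eqref{NLSh}, with $\|u(0)-Q\|_{H^1}\leqslant\delta$ and $\delta$ small. There are $C^1$ functions $\gamma,\omega,y,\beta,z$ of $t\geqslant0$ such that $u(t,\cdot+y)=e^{i(\gamma+\beta x)}(P+\eta)$, with the following properties.
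\begin{itemize}
\item \textit{(Stability and orthogonality.)} $|\omega-1|+|\beta|+|z|+\|\eta\|_{H^1}\leqslant C\delta$, and $\langle i\eta,\Psi_j\rangle=0$ for all $j$.
\item \textit{(Parameters.)} Let $m_1=\dot\gamma-\omega-\beta\dot y+\beta^2$, $m_2=\dot\omega$, $m_3=\dot y-2\beta$, $m_4=\dot\beta$ and $m_5+im_6=\dot z+i\lambda_\omega z$. Then
\begin{equation}\label{m}
|m|\leqslant C\big(|z|^2+\delta\|\eta\|_{-\alpha}\big).
\end{equation}
\item \textit{(Equation.)} Let $E=N(P)-N(Q_\omega)-N'(Q_\omega)[z,\xi_\omega]$ and $\mathcal M=-i\sum_jm_j\Psi_j$. Then
\begin{align}
i\,\partial_t\eta&=-\eta''+(\omega+m_1+\dot\beta x)\eta+im_3\eta'-N(\eta)-\mathcal R,\label{eq1}\\
i\,\partial_t\eta&=\mathcal L\eta-E+\mathcal M+F,\label{eq2}
\end{align}
where
\begin{equation}\label{err}
\|E\|_{2\alpha}\leqslant C|z|^2,\qquad \|\mathcal R\|_{2\alpha}\leqslant C\big(|z|^2+\|\eta\|_{-\alpha}\big),\qquad \|F\|_{-2\alpha}\leqslant C\delta\big(\|\eta\|_{-\alpha}+\|\eta'\|_{-\alpha}\big).
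\end{equation}
\end{itemize}
\end{leftbar}

\textit{Proof.} The decomposition follows from Proposition 1 and the implicit function theorem. The parameters are $C^1$ because $u\in C^1(\R,H^{-1})$. Substituting in \eqref{NLSh} and using \eqref{bracket}, we get \eqref{eq1} and \eqref{eq2} with
\begin{align*}
\mathcal R&=N(P+\eta)-N(P)-N(\eta)+E-\mathcal M,\\
F&=(\mathcal L_\omega-\mathcal L)\eta-\big(N(P+\eta)-N(P)-N'(Q_\omega)\eta\big)+(m_1+\dot\beta x)\eta+im_3\eta' .
\end{align*}
Each non-linear term is an integral against $\dd K_h(r)$ of three factors evaluated at $x$ or $x-r$. Weights can be moved between these two points at a cost $e^{4|r|}$. Each term of $N(P+\eta)-N(P)-N(\eta)$ contains a factor $P$ and a factor $\eta$. Each non-linear term of $F$ contains a factor $\eta$ and another factor bounded by $C\delta$. So \eqref{err} follows from \eqref{m}.

To prove \eqref{m}, differentiate $\langle i\eta,\Psi_j\rangle=0$ using \eqref{eq2}. By \eqref{ker} and \eqref{bracket}, $\mathcal L\Psi_j^*$ is a real combination of the $i\Psi_k^*$. The orthogonality relations then give $|\langle\mathcal L\eta,\Psi_j\rangle|\leqslant C\delta\|\eta\|_{-\alpha}$. Moreover
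\[ |\langle F,\Psi_j\rangle|+|\langle i\eta,\partial_t\Psi_j\rangle|\leqslant C\delta\big(\|\eta\|_{-\alpha}+|m|\big). \]
Hence $|\langle\mathcal M,\Psi_j\rangle|\leqslant C(|z|^2+\delta\|\eta\|_{-\alpha}+\delta|m|)$, and we invert the matrix $(\langle i\Psi_j,\Psi_k\rangle)$. \hfill\qedsymbol

The orthogonality relations and the parity of $P$ give
\begin{equation}\label{cons}
\|u\|^2=\|P\|^2+\|\eta\|^2,\qquad \im\int_\R\overline u\,u'=\beta\|u\|^2+\im\int_\R\overline\eta\,\eta' .
\end{equation}
In sections 4, 6 and 7 we assume that $u(0)$ is a Schwartz function, which justifies all the computations. This assumption is removed in section 8.

\section{The virial estimate at large scale}
We use the weights of \cite{Ko1}. Let $\chi:\R\to[0,1]$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $A\geqslant2/\alpha$ set
\[ \zeta_A=\exp\Big(-\frac{|x|}A(1-\chi)\Big),\qquad v=\zeta_A\eta,\qquad \Sigma=\big(\|v'\|^2+\|\eta\|_{-\alpha}^2\big)^{1/2}. \]
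We have $e^{-|x|/A}\leqslant\zeta_A\leqslant Ce^{-|x|/A}$ and $|(\ln\zeta_A)'|+|(\ln\zeta_A)''|\leqslant C/A$, and $(\ln\zeta_A)''$ is supported in $[-2,2]$. Also $|v|\leqslant C(1+|x|)^{1/2}\Sigma$. It follows that
\begin{equation}\label{Sigma}
\|\eta'\|_{-\alpha}+\|\eta'\|_{L^2(|x|\leqslant2A)}+A^{-1}\|\eta\|_{L^2(|x|\leqslant2A)}\leqslant C\Sigma .
\end{equation}

\begin{leftbar}
\textbf{Proposition 3.} There is $C_0>0$ such that, if $A\delta$ is small enough, then for all $t>0$,
\[ \int_0^t\Sigma^2\leqslant C_0A\delta^2+C_0\int_0^t\big(\|\eta\|_{-\alpha}^2+|z|^4\big). \]
Moreover,
\begin{equation}\label{beta}
|\dot\beta|+\Big|\frac{\mathrm d}{\mathrm dt}\|\eta\|^2\Big|\leqslant C\big(|z|^2+\|\eta\|_{-\alpha}\big)\Sigma .
\end{equation}
\end{leftbar}

\textit{Proof.} Let $\varrho=|\eta|^2$. For a smooth real function $\varphi$, bounded together with its derivatives, set $\mathbf I=\int\varphi\im(\overline\eta\eta')$. Then $\dot{\mathbf I}=\langle i\,\partial_t\eta,2\varphi\eta'+\varphi'\eta\rangle$, and \eqref{eq1} gives
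\begin{equation}\label{vir}
\dot{\mathbf I}=\int_\R\Big(2\varphi'|\eta'|^2-\frac12\varphi'''\varrho\Big)-\dot\beta\int_\R\varphi\varrho-m_3\int_\R\varphi'\im(\overline\eta\eta')-\mathbf N-\langle\mathcal R,2\varphi\eta'+\varphi'\eta\rangle,
\end{equation}
where $\mathbf N=\int(K_h*\varrho)(\varphi\varrho)'$. We average this expression of $\mathbf N$ with the one obtained by integrating by parts. Since $K_h$ is even,
\begin{equation}\label{Nterm}
\mathbf N=\frac12\iint\varrho(x+r)\Big(\big(\varphi(x)-\varphi(x+r)\big)\varrho'(x)+\varphi'(x)\varrho(x)\Big)\dd x\dd K_h(r).
\end{equation}

Take first $\varphi=1$. Then $\mathbf N=0$, and \eqref{cons} gives $\dot{\mathbf I}=-\dot\beta\|u\|^2$. Hence $\|P\|^2\dot\beta=2\langle\mathcal R,\eta'\rangle$. By \eqref{eq1} we also have $\frac{\mathrm d}{\mathrm dt}\|\eta\|^2=-2\langle\mathcal R,i\eta\rangle$. This proves \eqref{beta}.

Now take $\varphi=\int_0^x\zeta_A^2$, so that $|\varphi|\leqslant\min(|x|,CA)$. The first integral in \eqref{vir} equals
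\[ 2\|v'\|^2+\int_\R(\ln\zeta_A)''|v|^2\geqslant2\Sigma^2-C\|\eta\|_{-\alpha}^2 . \]
Since $\varphi'\im(\overline\eta\eta')=\im(\overline vv')$, the terms containing $\dot\beta$, $m_3$ and $\mathcal R$ are bounded by
\[ CA\delta^2|\dot\beta|+C\delta|m|\Sigma+C\|\mathcal R\|_{2\alpha}\Sigma\leqslant C\big(|z|^2+\|\eta\|_{-\alpha}\big)\Sigma . \]

It remains to estimate $\mathbf N$. As in \cite{Ko1}, an integration by parts on each half-line, whose boundary term at $0$ is negative, gives
\[ \|\zeta_A\varrho\|^2\leqslant\int_\R e^{2|x|/A}|v|^4\leqslant2A\int_\R e^{2|x|/A}|v|^3|v'|\leqslant CA\delta\,\|\zeta_A\varrho\|\,\|v'\| . \]
Thus $\|\zeta_A\varrho\|\leqslant CA\delta\|v'\|$. In \eqref{Nterm} we use
\[ |\varphi(x)-\varphi(x+r)|\leqslant Ce^{|r|}\zeta_A^2(x),\qquad \zeta_A|\varrho'|\leqslant C\big(\delta|v'|+\zeta_A\varrho\big),\qquad \zeta_A(x)\leqslant Ce^{|r|}\zeta_A(x+r). \]
The Cauchy--Schwarz inequality then yields
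\[ |\mathbf N|\leqslant C\|\zeta_A\varrho\|\big(\delta\|v'\|+\|\zeta_A\varrho\|\big)\leqslant CA^2\delta^2\Sigma^2 . \]
Altogether $\dot{\mathbf I}\geqslant\Sigma^2-C(\|\eta\|_{-\alpha}^2+|z|^4)$. We integrate and use $|\mathbf I|\leqslant CA\delta^2$. \hfill\qedsymbol

\section{Proof of the Fermi golden rule}
In this section $\varepsilon>0$. Let $g=f_{1,2\lambda_1}$ be given by Lemma 2 with $\lambda_0=2$. It is real and even, and
\[ Lg=2\lambda_1\sigma g,\qquad \|g-g^0\|_{H^2_{-1/8}}\leqslant C\varepsilon . \]
Since $Vg\in L^2_{1/8}$ and $2\lambda_1>1$, both $g$ and $g'$ are bounded. We define
\begin{equation}\label{Gamma}
\Gamma=\int_\R S\cdot g,\qquad S=K_h*\big(Q(\xi_1+\xi_2)\big)\,\xi+K_h*(\xi_1\xi_2)\,(Q,Q),
\end{equation}
where $\xi_1,\xi_2$ are the components of $\xi$.

We now treat $u$ and $\overline u$ as independent unknowns. For a pair $U$, set
\[ \mathcal N_h(U)=\big(K_h*(U_1U_2)\big)U,\qquad \mathcal F_h(U)=-U''+U-\mathcal N_h(U),\qquad (U\,|\,\widetilde U)=\int_\R\big(U_1\widetilde U_2+U_2\widetilde U_1\big). \]
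With $\mathbf Q=(Q,Q)$ we have $\mathcal F_h(\mathbf Q)=0$, $\mathcal F_h'(\mathbf Q)=L$ and $S=\frac12\mathcal N_h''(\mathbf Q)(\xi,\xi)$. For the pairing $(\cdot\,|\,\cdot)$, the operator $\sigma$ is antisymmetric, and $\mathcal N_h$ is the gradient of $\frac12\int(K_h*\rho)\rho$, where $\rho=U_1U_2$. So the multilinear forms defined by the derivatives of $\mathcal N_h$ are symmetric.

The next lemma provides a solution of the complexified cubic equation that contains both $\xi^0$ and $\check g^0$. It comes from Hirota's two-soliton formula \cite{Hi}, with wave numbers $(1,0)$ in the first component and $(1,\pm i)$ in the second. We verify it directly.

\begin{leftbar}
\textbf{Lemma 5.} Let $\mu,\nu$ be formal variables with $\nu^2=0$. Let $\mathsf D=\mu\partial_\mu-2\nu\partial_\nu$ and $p=2\sin x\sinh x$, and set
\[ \tau_0=\cosh x+\mu+\nu(\cos x-\mu p),\qquad \tau_1=1+\mu\cosh x-\mu\nu\cos x,\qquad \tau_2=1+\nu(p-4\mu\cos x). \]
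Then $U=\sqrt2\,(\tau_1/\tau_0,\tau_2/\tau_0)=\sum U_{jk}\mu^j\nu^k$ satisfies
\[ U_1U_2=2(\ln\tau_0)'',\qquad \mathcal F_0(U)=\sigma\mathsf DU . \]
Moreover $U_{00}=\mathbf Q^0$, $U_{10}=\xi^0$ and $U_{01}=\check g^0$. Together with their derivatives, $U_{20}$ and $U_{11}$ are $O(e^{-|x|})$ and $U_{21}$ is bounded.
\end{leftbar}

\textit{Proof.} Write $a=\cos x$, $d=\cosh x$ and $B(\tau)=\tau''\tau_0-2\tau'\tau_0'+\tau\tau_0''$. We have $p''=4ad$ and $p'\sinh x=2a\sinh^2x+pd$. Expanding each expression gives
\begin{align*}
\tau_0\tau_0''-(\tau_0')^2&=\tau_1\tau_2=1+\mu d+\nu\big(p+\mu(pd-5a)-4\mu^2ad\big),\\
\tau_1\tau_0-B(\tau_1)&=\tau_0\mathsf D\tau_1-\tau_1\mathsf D\tau_0=\mu\sinh^2x+\nu\big(2a+\mu(4ad-p)+2\mu^2(a-pd)\big),\\
\tau_2\tau_0-B(\tau_2)&=\tau_2\mathsf D\tau_0-\tau_0\mathsf D\tau_2=\mu+\nu\big(2pd-2a+4\mu(p-ad)-8\mu^2a\big).
\end{align*}
The first line is the formula for $U_1U_2$. Since $(\tau/\tau_0)''+2(\ln\tau_0)''\,\tau/\tau_0=B(\tau)/\tau_0^2$, the other two lines give the equation. The remaining claims are read from
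\[ \frac1{\tau_0}=\frac s{1+\mu s}-\nu\,\frac{s^2(a-\mu p)}{(1+\mu s)^2},\qquad ps=2T\sin x .\tag*{\qedsymbol} \]

Write $U_1U_2=\sum\rho_{jk}\mu^j\nu^k$. By Lemma 5,
\begin{equation}\label{rho}
\begin{gathered}
\rho_{00}=2s^2,\qquad \rho_{10}=2s'',\qquad \rho_{20}=-(s^2)'',\qquad \rho_{01}=2(s\cos x)'',\\
\rho_{11}=-2(2T\sin x+s^2\cos x)'',\qquad \rho_{21}=2(2sT\sin x+s^3\cos x)'' .
\end{gathered}
\end{equation}

\begin{leftbar}
\textbf{Lemma 6.} We have $\Gamma=\varepsilon\Gamma_n+O(h\varepsilon)$, where
\[ \Gamma_n=\int_\R\big(\rho_{21}W\rho_{00}+\rho_{11}W\rho_{10}+\rho_{01}W\rho_{20}\big). \]
\end{leftbar}

\textit{Proof.} For $X=(\mathbf q,f,\tilde f)\in H^2_{1/2}\times H^2_{-1/8}\times H^2_{-1/8}$ and $\lambda\in\R$, set
\begin{align*}
\mathcal J_h(X,\lambda)={}&\tfrac12\big(\mathcal N_h''(\mathbf q)(f,f)\,\big|\,\tilde f\big)-\big((\mathcal F_h'(\mathbf q)+2\lambda\sigma)\tilde f\,\big|\,U_{20}\big)\\
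&-\big((\mathcal F_h'(\mathbf q)-\lambda\sigma)f\,\big|\,U_{11}\big)-\big(\mathcal F_h(\mathbf q)\,\big|\,U_{21}\big).
\end{align*}
Each term contains one of the factors $\mathbf q$, $U_{20}$, $U_{11}$, and at most three factors of growth $e^{|x|/8}$. Hence $\mathcal J_h$ is a continuous polynomial, and its coefficients differ from those of $\mathcal J_0$ by $O(h)$. At $X_h=(\mathbf Q,\xi,\check g)$ and $\lambda=\lambda_1$ the last three terms vanish, so that
\[ \Gamma=\mathcal J_h(X_h,\lambda_1). \]

Let $X_0=(U_{00},U_{10},U_{01})$. The coefficients of $\mu^2$, $\mu\nu$ and $\mu^2\nu$ in the equation of Lemma 5 read
\begin{align*}
(L^0-2\sigma)U_{20}&=\tfrac12\mathcal N_0''(U_{10},U_{10}),\\
(L^0+\sigma)U_{11}&=\mathcal N_0''(U_{10},U_{01}),\\
L^0U_{21}&=\mathcal N_0''(U_{20},U_{01})+\mathcal N_0''(U_{10},U_{11})+\tfrac12\mathcal N_0'''(U_{10},U_{10},U_{01}),
\end{align*}
where the derivatives of $\mathcal N_0$ are taken at $U_{00}$. These identities say that the derivatives of $\mathcal J_0(\cdot,1)$ with respect to $\tilde f$, $f$ and $\mathbf q$ vanish at $X_0$. The first one also gives $\mathcal J_0(X_0,1)=0$. Since $X_h-X_0=O(\varepsilon)$ and $\lambda_1-1=O(\varepsilon^2)$, we conclude that
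\[ \Gamma=\mathcal J_h(X_0,1)-\mathcal J_0(X_0,1)+O(h\varepsilon). \]
The part of $\mathcal J_h(X_0,1)$ that involves the kernel is the coefficient of $\mu^2\nu$ in $\frac12\int(K_h*\rho)\rho$, with $\rho=U_1U_2$. It equals
\[ \int_\R\big(\rho_{21}\,K_h*\rho_{00}+\rho_{11}\,K_h*\rho_{10}+\rho_{01}\,K_h*\rho_{20}\big). \]
The lemma now follows from \eqref{Kh}. \hfill\qedsymbol

\begin{leftbar}
\textbf{Lemma 7.} For every $n\geqslant1$, $\Gamma_n<0$.
\end{leftbar}

\textit{Proof.} By \eqref{FT} and \eqref{rho},
\begin{gather*}
\hat\rho_{00}=\frac{2\pi k}{\Sh(k)},\qquad \hat\rho_{10}=-\frac{2\pi k^2}{\Ch(k)},\qquad \hat\rho_{20}=\frac{\pi k^3}{\Sh(k)},\\
\hat\rho_{21}=-\frac{\pi k^2}2\sum_\pm\frac{k^2\pm6k+6}{\Ch(k\pm1)},\qquad \hat\rho_{11}=\pi k^2\sum_\pm\pv\frac{k\pm3}{\Sh(k\pm1)},\qquad \hat\rho_{01}=-\pi k^2\sum_\pm\frac1{\Ch(k\pm1)} .
\end{gather*}
In Parseval's formula the two signs contribute equally. Hence $\Gamma_n=-2\pi(\mathcal A_n+\mathcal B_n)$, where
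\[ \mathcal A_n=\int_\R\frac{k^{2n+3}(k^2+3k+3)}{\Sh(k)\Ch(k+1)}\dd k,\qquad \mathcal B_n=\pv\int_\R\frac{k^{2n+4}(k+3)}{\Ch(k)\Sh(k+1)}\dd k . \]
The integrand of $\mathcal A_n$ is non-negative, so $\mathcal A_n>0$.

We first compute a few values. Note that
\[ \frac{\Ch(1)}{\Sh(k)\Ch(k+1)}=\coth\frac{\pi k}2-\tanh\frac{\pi(k+1)}2,\qquad \frac{\Ch(1)}{\Ch(k)\Sh(k+1)}=\coth\frac{\pi(k+1)}2-\tanh\frac{\pi k}2 . \]
For $0<t<\pi$, Euler's integrals are $\int e^{tk}(e^{\pi k}+1)^{-1}\dd k=1/\sin t$ and $\pv\int e^{tk}(e^{\pi k}-1)^{-1}\dd k=-\cot t$. By analyticity we deduce, for $|t|<\pi$,
\begin{align*}
\frac{\Ch(1)}2\pv\int_\R\frac{e^{tk}\dd k}{\Sh(k)\Ch(k+1)}&=\frac{e^{-t}-\cos t}{\sin t}=:\sum_{j\geqslant0}a_j\frac{t^j}{j!},\\
\frac{\Ch(1)}2\pv\int_\R\frac{e^{tk}\dd k}{\Ch(k)\Sh(k+1)}&=\frac{1-e^{-t}\cos t}{\sin t}=:\sum_{j\geqslant0}b_j\frac{t^j}{j!} .
\end{align*}
Thus $\frac{\Ch(1)}2\mathcal A_n=a_{2n+5}+3a_{2n+4}+3a_{2n+3}$ and $\frac{\Ch(1)}2\mathcal B_n=b_{2n+5}+3b_{2n+4}$. The Taylor expansions give
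\[ a_5=\frac83,\quad a_6=-\frac{104}{21},\quad a_7=\frac{38}3,\qquad b_6=-\frac{127}{21},\quad b_7=\frac{43}3,\quad b_8=-\frac{295}9,\quad b_9=100 . \]
Therefore
\[ \frac{\Ch(1)}2\,(\mathcal A_1,\mathcal B_1,\mathcal B_2)=\Big(\frac{122}{21},-\frac{80}{21},\frac53\Big),\qquad \Gamma_1=-\frac{8\pi}{\Ch(1)}<0 . \]

For $n\geqslant2$ it suffices to show that $\mathcal B_n>0$. Grouping $k$ and $-k$, we find
\[ \mathcal B_{n+1}-\mathcal B_n=\int_0^{+\infty}k^{2n+4}\,\frac{2(k^2-1)}{\Sh(k)^2-\Sh(1)^2}\Big(\Ch(1)\,k\tanh\frac{\pi k}2-3\Sh(1)\Big)\dd k . \]
The fraction is positive. The last factor is increasing and vanishes at some $k_0>0$. So the integrand has the sign of $k^2-k_0^2$, which implies
\[ \mathcal B_{n+2}-\mathcal B_{n+1}\geqslant k_0^2\,(\mathcal B_{n+1}-\mathcal B_n). \]
Since $\mathcal B_2>\mathcal B_1$, the sequence $(\mathcal B_n)_{n\geqslant1}$ is increasing, and $\mathcal B_n\geqslant\mathcal B_2>0$ for $n\geqslant2$. \hfill\qedsymbol

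Proposition 2 and Lemmas 6 and 7 prove Theorem 1. In particular $\Gamma\neq0$ for $h$ small.

\textit{Remark 4.} The computation can be checked in two ways. For $n=0$ the perturbation preserves integrability, and the formula does give $0$, since $(a_3,a_4,b_4,b_5)=(1,-\frac43,-\frac53,\frac{10}3)$. For $n=1$ we get $\Gamma/\kappa\to-12\pi/\cosh(\pi/2)$. This is also the ratio for the quintic perturbation, where \cite{Ma0} finds the coefficients $\frac{32\pi\sqrt2}{3\cosh(\pi/2)}$ and $\frac89$ with a constant $\Gamma$ normalized as $-\sqrt2$ times ours. The agreement is expected, since the two perturbations are formally equivalent at first order.

\section{Control of the internal mode component}

\begin{leftbar}
\textbf{Proposition 4.} If $A$ is large enough, and $\delta$ is small enough depending on $A$, then for all $t>0$,
\[ \int_0^t|z|^4\leqslant C_A\delta^2+\frac C{\sqrt A}\int_0^t\Sigma^2 . \]
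\end{leftbar}

\textit{Proof.} Let $\chi_A=\chi(\cdot/A)$, $G=[z^2,g]$ and $\mathbf J=\langle i\eta,\chi_AG\rangle$. By \eqref{m},
\begin{equation}\label{z2}
\frac{\mathrm d}{\mathrm dt}z^2=-2i\lambda_1z^2+\varpi,\qquad |\varpi|\leqslant C\delta\big(|z|^2+\Sigma\big).
\end{equation}
By \eqref{bracket}, $i\,\partial_tG=\mathcal LG+i[\varpi,g]$. Together with \eqref{eq2}, this gives
\[ \dot{\mathbf J}=\big\langle\eta,\mathcal L(\chi_AG)-\chi_A\mathcal LG\big\rangle+\langle F,\chi_AG\rangle-\langle\eta,i\chi_A[\varpi,g]\rangle+\langle\mathcal M,\chi_AG\rangle-\langle E,\chi_AG\rangle . \]

In the first term, the second derivative contributes $\langle2\chi_A'\eta'+\chi_A''\eta,G\rangle$. This is $O(A^{-1/2}|z|^2\Sigma)$ by \eqref{Sigma}. The convolution contributes $O(A^{-1}|z|^2\Sigma)$, because $|\chi_A(x)-\chi_A(x-r)|\leqslant C|r|/A$.

The second and third terms are bounded by $C_A\delta(|z|^4+\Sigma^2)$, by \eqref{err} and \eqref{z2}.

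For the fourth term, note that $\pm2\lambda_1$ are not eigenvalues of $\sigma L$ on $\mathcal D$. By \eqref{orth}, $\Pi g=\Pi\check g=0$, and so $\langle i\Psi_j^*,G\rangle=0$. Hence
\[ |\langle\mathcal M,\chi_AG\rangle|\leqslant C(\delta+A^{-1})|m|\,|z|^2 . \]

For the last term, expanding $N$ gives $E=[z^2,S]+|z|^2S_0+O(\delta|z|^2)$ in $L^2_{2\alpha}$, where $S_0$ is a fixed real function. Hence, for some real constants $c_1$ and $c_2$,
\[ \langle E,\chi_AG\rangle=\Gamma|z|^4+\re\big(c_1z^4+c_2|z|^2z^2\big)+O\big((\delta+A^{-1})|z|^4\big). \]
We remove the oscillating terms by setting
\[ \widetilde{\mathbf J}=\mathbf J-\im\Big(\frac{c_1}{4\lambda_1}z^4+\frac{c_2}{2\lambda_1}|z|^2z^2\Big). \]
Using \eqref{z2} again, we arrive at
\[ \Big|\frac{\mathrm d\widetilde{\mathbf J}}{\mathrm dt}+\Gamma|z|^4\Big|\leqslant\big(CA^{-1/2}+C_A\delta\big)\big(|z|^4+\Sigma^2\big). \]
Since $\Gamma\neq0$ and $|\widetilde{\mathbf J}|\leqslant C_A\delta^2$, the result follows by integration. \hfill\qedsymbol

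\section{The local estimate}
The next lemma takes the place of the transformed problem of \cite{Ma0,Ri2} and of the smoothing estimates of \cite{Cu}.

\begin{leftbar}
\textbf{Lemma 8.} For every $\theta>0$ there is $C_\theta>0$ such that, for all $\Omega\in\R$ and all $f\in H^2(\R,\C^2)$,
\[ \|f\|_{-\alpha/2}^2\leqslant\theta\|f'\|^2+C_\theta\Big(\|(L-\Omega\sigma)f\|_{-2\alpha}^2+|\Pi f|^2\Big). \]
\end{leftbar}

\textit{Proof.} Otherwise there are $\Omega_j\in\R$ and $f^{(j)}$ such that
\[ \|f^{(j)}\|_{-\alpha/2}=1,\qquad \|\partial_xf^{(j)}\|^2\leqslant\theta^{-1},\qquad \|(L-\Omega_j\sigma)f^{(j)}\|_{-2\alpha}+|\Pi f^{(j)}|\to0 . \]
These functions are equicontinuous and bounded by $C_\theta(1+|x|)^{1/2}$. A subsequence converges in $L^2_{-\alpha/2}$ to some $f\neq0$ with $f'\in L^2$ and $\Pi f=0$. Then $\Omega_j\sigma f^{(j)}\to Lf$ as distributions. Since $f\neq0$, the sequence $\Omega_j$ has a finite limit $\Omega$, and $Lf=\Omega\sigma f$. By Proposition 2, $f\in\mathcal D$. This is impossible, because $\Pi$ is injective on $\mathcal D$. \hfill\qedsymbol

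\begin{leftbar}
\textbf{Proposition 5.} Let $\theta>0$. If $A^{-1}$ and $\delta$ are small enough, depending on $\theta$, then for all $t>0$,
\[ \int_0^t\|\eta\|_{-\alpha}^2\leqslant C_\theta\delta^2+C_\theta\int_0^t|z|^4+2\theta\int_0^t\Sigma^2 . \]
\end{leftbar}

\textit{Proof.} By \eqref{eq2}, the function $v=\zeta_A\eta$ solves $i\,\partial_tv=\mathcal Lv+\widetilde F$, where
\[ \widetilde F=\zeta_A(F+\mathcal M-E)+\zeta_A\mathcal L\eta-\mathcal L(\zeta_A\eta). \]
We have $|\zeta_A'|+|\zeta_A''|\leqslant C/A$, $|\zeta_A(x)-\zeta_A(x-r)|\leqslant C|r|/A$ and $|1-\zeta_A|\leqslant|x|/A$. With \eqref{m}, \eqref{err}, \eqref{Sigma} and the orthogonality relations of Lemma 4, this gives
\begin{equation}\label{Ft}
\|\widetilde F\|_{-2\alpha}+|\Pi(v,\overline v)|\leqslant C|z|^2+C(\delta+A^{-1})\Sigma .
\end{equation}

We may assume $t\geqslant2$. Let $\vartheta:\R\to[0,1]$ be a smooth function of time, supported in $[0,t]$, equal to $1$ on $[1,t-1]$, with $|\dot\vartheta|\leqslant2$. The pair $\mathbf v=\vartheta\,(v,\overline v)$ satisfies
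\[ i\sigma\,\partial_t\mathbf v-L\mathbf v=\mathbf F:=\vartheta\,(\widetilde F,\overline{\widetilde F})+i\dot\vartheta\,\sigma(v,\overline v). \]
Integrating against $e^{i\Omega t'}\dd t'$, we get $(L-\Omega\sigma)\hat{\mathbf v}(\Omega)=-\hat{\mathbf F}(\Omega)$ for every $\Omega\in\R$. We apply Lemma 8 to $\hat{\mathbf v}(\Omega)$ and integrate in $\Omega$. By Plancherel's theorem and \eqref{Ft},
\[ \int_1^{t-1}\|v\|_{-\alpha/2}^2\leqslant\theta\int_0^t\|v'\|^2+C_\theta\delta^2+C_\theta\int_0^t\Big(|z|^4+(\delta^2+A^{-2})\Sigma^2\Big). \]
Since $A\geqslant2/\alpha$, we have $\|\eta\|_{-\alpha}\leqslant\|v\|_{-\alpha/2}$. The two remaining unit intervals of time contribute $O(\delta^2)$. \hfill\qedsymbol

\section{Final estimates and convergence of the parameters}
Take $\theta=1/(8C_0)$, with $C_0$ as in Proposition 3. Inserting Propositions 5 and 4 into Proposition 3, we obtain
\[ \int_0^t\Sigma^2\leqslant C_A\delta^2+\Big(\frac14+\frac C{\sqrt A}\Big)\int_0^t\Sigma^2 . \]
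We fix $A$ large, and then take $\delta$ small. From now on constants may depend on $A$. With Proposition 4 we get $\int_0^{+\infty}(\Sigma^2+|z|^4)\leqslant C\delta^2$. Set
\[ \mathbf M(t)=|z|^4+\int_\R\sech(2\alpha x)\,|\eta|^2 . \]
By \eqref{m}, \eqref{eq1} and \eqref{beta}, we then have
\begin{equation}\label{final}
\int_0^{+\infty}\mathbf M\leqslant C\delta^2,\qquad |\mathbf M(t)-\mathbf M(t')|\leqslant C|t-t'|,\qquad \operatorname{Var}\beta+\operatorname{Var}\|\eta\|^2\leqslant C\delta^2,
\end{equation}
where $\operatorname{Var}$ is the total variation on $[0,+\infty)$.

So far the initial data were Schwartz functions, but the constants in \eqref{final} do not depend on them. On bounded time intervals, the solution and its decomposition depend continuously on $u(0)\in H^1$. By density, \eqref{final} holds for every $u(0)$ close enough to $Q$ in $H^1$.

The function $\mathbf M$ is non-negative, integrable and Lipschitz, so it tends to $0$. Hence $z\to0$ and $\|\eta\|_{-\alpha}\to0$. Since $\eta$ is bounded in $H^1$, it tends to $0$ uniformly on bounded intervals.

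By \eqref{final}, $\beta$ has a limit $\beta_+$ and $\|\eta\|^2$ converges. By \eqref{cons} and the conservation of mass, $\|P\|^2$ converges. As $z\to0$, so does $\|Q_\omega\|^2$. The derivative of $\omega\mapsto\|Q_\omega\|^2$ is positive near $1$, so $\omega$ has a limit $\omega_+$. By \eqref{m} we have $m\to0$, and therefore $\dot y\to2\beta_+$ and $\dot\gamma\to\omega_++\beta_+^2$. Finally,
\[ e^{-i\gamma(t)}u(t,\cdot+y(t))=e^{i\beta x}\big(Q_\omega+[z,\xi_\omega]+\eta\big)\ \longrightarrow\ e^{i\beta_+x}Q_{\omega_+} \]
uniformly on bounded intervals, and $|\omega_+-1|+|\beta_+|\leqslant C\delta$ by Lemma 4. Returning to the original variables, we obtain Theorem 2. \hfill\qedsymbol

\end{document}
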